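# The essential image of the categorical $p$-adic local Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johansson–Newton–Wang-Erickson ($p\ge5$) and Dowd ($p=3$) embed the blocks of locally finite representations of $\mathrm{GL}_2(\mathbb Q_p)$ into sheaves on stacks of Galois representations. We upgrade this embedding to an equivalence onto an explicit subcategory, for every prime $p$. The image is the right orthogonal of a sequence of Eisenstein series, and these complete it to a semiorthogonal decomposition of the category of odd coherent complexes. We also show that the functor has amplitude $[-1,0]$ and compute it on parabolic inductions and on irreducible representations.

## 1. Introduction

### 1.1. Context

Let $G=\mathrm{GL}_2(\mathbb Q_p)$ and $\Gamma=\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. Let $\mathcal C$ be a block of the category of locally finite smooth representations of $G$ on $\mathcal O$-modules with central character $\zeta$. It corresponds to a semisimple residual representation $\bar\rho$ of $\Gamma$. Let $\mathfrak X$ be the algebraized stack of representations of $\Gamma$ with determinant $\zeta\varepsilon$ and the residual pseudorepresentation of $\bar\rho$.

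**Theorem 1.1** ([JNW26] for $p\ge5$, [Dow26] for $p=3$). *If $p\ge3$, there is a fully faithful functor $\mathcal D(\mathcal C)\to\mathrm{IndCoh}(\mathfrak X)$.*

This theorem does not say which sheaves come from representations, or what else lives on $\mathfrak X$. For $p=3$ it also leaves open whether the functor has bounded amplitude [Dow26, §5.5]. We settle these questions by one argument for all primes, including $p=2$.

### 1.2. Main results

Let $(R,\mathfrak m)$ be the pseudodeformation ring of $\bar\rho$ with determinant $\zeta\varepsilon$. Let $\Lambda$ be the endomorphism ring of the injective cogenerator of $\mathcal C$ chosen in §3.1. It is a finite $R$-algebra, and Morita theory identifies $\mathcal C$ with the category of $\mathfrak m$-power torsion right $\Lambda$-modules. Write $\mathcal C^{\rm fl}\subset \mathcal C$ for the objects of finite length.

The central $\mu_2\subset\mathrm{SL}_2$ splits $D^b(\mathfrak X)=D^b(\mathrm{Coh}\,\mathfrak X)$ into an even and an odd part. The universal bundle $V$ is odd. Let $\Xi$ be the set of characters occurring in $\bar\rho$, and let $R_T=\prod_{\chi\in\Xi}R_\chi$ be the product of their universal deformation rings. Let $\mathfrak X_B$ classify representations together with a stable line $\mathcal L\subset V$. There are maps
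$$\operatorname{Spec}R_T\xleftarrow{\ q\ }\mathfrak X_B\xrightarrow{\ \mathrm{pr}\ }\mathfrak X,$$
where $q$ records the character on $V/\mathcal L$. For $w\in\mathbb Z$ define
$$\mathrm{Eis}_w:D^b(\mathrm{mod}\,R_T)\to D^b(\mathfrak X),\qquad M\mapsto \mathrm{pr}_*(q^*M\otimes\mathcal L^w).$$
The *window* is the full subcategory
$$\mathcal W=\{\mathcal F\in D^b(\mathfrak X):\ \mathrm{RHom}(\mathrm{Eis}_w(R_T),\mathcal F)=0\text{ for all }w\ge0\}.$$

**Theorem 1.2.** *Let $p$ be any prime and $\mathcal C$ any block as in §1.5.*

*(a) There is a coherent sheaf $W$ on $\mathfrak X$ with $\mathrm{REnd}(W)=\Lambda$. The functor $F=-\otimes^L_\Lambda W$ has amplitude $[-1,0]$ and is an equivalence*
$$F:D^b(\mathrm{mod}\,\Lambda)\xrightarrow{\ \sim\ }\mathcal W^{\rm odd}.$$

*(b) The functors $\mathrm{Eis}_w$ are fully faithful for $w\ge0$, and there is a semiorthogonal decomposition*
$$D^b(\mathfrak X)^{\rm odd}=\big\langle\operatorname{im}F,\ \operatorname{im}\mathrm{Eis}_1,\ \operatorname{im}\mathrm{Eis}_3,\ \operatorname{im}\mathrm{Eis}_5,\dots\big\rangle .$$

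*(c) On complexes with $\mathfrak m$-power torsion cohomology this restricts to*
$$D^b_{\mathfrak m}(\mathfrak X)^{\rm odd}=\big\langle D^b(\mathcal C^{\rm fl}),\ D^b(\mathcal C_{\mathsf T}^{\rm fl}),\ D^b(\mathcal C_{\mathsf T}^{\rm fl}),\dots\big\rangle .$$
*Here $\mathcal C^{\rm fl}_{\mathsf T}$ is the category of finite length representations of the diagonal torus $\mathsf T\subset G$, with central character $\zeta$, whose constituents are among the characters $\delta_\chi=\chi\otimes\bar\zeta\chi^{-1}$, $\chi\in\Xi$.*

In particular, $F$ reaches every odd complex if and only if the block is supersingular. Theorem 1.1 follows for all $p$ (Corollary 6.3). The sheaf $W$ agrees with the kernel $\mathfrak W_{\rm tf}$ of [Dow26] up to repeated summands (Remark 5.4), so the theorem describes the image of the functor constructed there.

For $\chi\in\Xi$, let $\mathfrak X_\chi$ be the classical fibre of $q$ over the closed point $\chi$. Let $\pi_\chi$ be the infinite-dimensional constituent of the principal series $\operatorname{Ind}\delta_\chi$.

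**Theorem 1.3.** *There is an equivalence $U\mapsto M(U)$ from $\mathcal C_{\mathsf T}^{\rm fl}$ to finite length $R_T$-modules such that $F(\operatorname{Ind}U)\simeq\mathrm{Eis}_{-1}(M(U))$. Moreover*
$$F(\pi_\chi)\simeq\mathrm{pr}_*(\mathcal L^{-1}|_{\mathfrak X_\chi}),\qquad F(\chi\circ\det)\simeq\mathrm{pr}_*(\mathcal L^{-3}|_{\mathfrak X_\chi})[1]\quad\text{if }\chi^2=\bar\zeta,$$
*and both pushforwards are sheaves.*

Both theorems are proved in §6. The main idea is to embed $\mathfrak X$ in a space of triples of matrices. On that ambient space, membership in $\mathcal W$ becomes the condition that all weights lie in $[-3,3]$. The weights $\pm1$ are detected by $V$ and the weights $\pm3$ by the first Eisenstein series that is not fully faithful in general, $Z=\mathrm{Eis}_{-1}(R_T)$. The kernel is
$$W=V\oplus\ker(V\to Z).$$

### 1.3. Relation to earlier work

For $p\ge5$, Dotto–Emerton–Gee [DEG26] embed all smooth representations into sheaves on the Emerton–Gee stack. Emerton–Gee–Hellmann [EGH25, §7.5] sketch a computation of the image of that functor, as part of a semiorthogonal decomposition modelled on the stratification of $\mathrm{Bun}_G$. The details are deferred in [DEG26, Remark 1.1.2]. The expected shape of Theorem 1.2(c) is theirs. We prove it on the stacks of Galois representations, for all blocks and all primes. We do not prove the corresponding statement on the Emerton–Gee stack, and we do not give a representation-theoretic description of $\mathcal W^{\rm even}$.

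Decompositions into windows and parabolic inductions are due to Špenko–Van den Bergh [ŠV21], Pădurariu–Toda [PaT23] and Bu–Pădurariu–Toda [BPT26]; see [BK26] for $\ell$-adic parameters. Section 4 follows their method. We give full proofs because our base has mixed characteristic and our stabilizers need not be linearly reductive.

For $p\ge5$ the images of irreducible representations are computed in [JNW26]. Proposition 3.3 is a uniform version of resolutions in [Paš13, §§7, 10] and [Dow26, §3.2]. Comparing endomorphism rings by a depth argument, as in §5.3, is an idea of [Dow26].

### 1.4. Outline

Section 2 studies the equations of $\mathfrak X$ near the reducible locus. Section 3 contains the representation theory. Section 4 constructs the semiorthogonal decomposition, and §5 constructs $W$ and identifies its endomorphisms. Section 6 proves that $W$ generates the odd window.

### 1.5. Notation and conventions

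Let $L/\mathbb Q_p$ be a finite extension with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. Let $\varepsilon$ be the cyclotomic character and $\omega$ its reduction. We normalize class field theory as in [PT21]. The character $\zeta:\mathbb Q_p^\times\to\mathcal O^\times$ is continuous, and $\psi=\zeta\varepsilon$.

As in [JNW26] and [Dow26], we take $L$ large enough that the irreducible objects of $\mathcal C$ are absolutely irreducible. Then $\bar\rho$ is absolutely irreducible or a sum $\chi_1\oplus\chi_2$. We call the latter case *scalar* if $\chi_1=\chi_2$ and *multiplicity-free* otherwise.

Complexes are indexed cohomologically, and pushforwards and pullbacks are derived. We write $\mathrm{mod}\,\Lambda$ for finitely generated right modules. The notation $\langle\mathcal A_0,\mathcal A_1,\dots\rangle$ means that $\mathrm{Hom}(\mathcal A_j,\mathcal A_i)=0$ for $j>i$ and that every object is a finite extension of objects of the $\mathcal A_i$.

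Let $H=\mathrm{SL}_2$ over $\mathcal O$, with upper triangular Borel $B$, diagonal torus $T$ and standard representation $\mathrm{Std}$. The $B$-stable line $\mathcal L\subset\mathrm{Std}$ has weight $1$, so the unipotent radical of $B$ raises weights. The weights of a complex are those of its cohomology, and a subscript $n$ denotes the part of weight $n$.

## 2. Galois deformation theory

### 2.1. Moduli problems

Let $E^{\rm CH}$ be the universal Cayley–Hamilton algebra over $R$, and let $E$ be its maximal $\mathcal O$-torsion-free quotient. Let $\operatorname{Spec}A$ classify the homomorphisms $E^{\rm CH}\to M_2$ compatible with the pseudorepresentation. Then $\mathfrak X=[\operatorname{Spec}A/H]$ and $V=A\otimes\mathrm{Std}$. We use the following results, which hold for all $p$.

**(G1)** The algebra $E^{\rm CH}$ is finite over $R$, is a quotient of $\mathcal O[[\Gamma]]$, and has the constituents of $\bar\rho$ as its simple modules. Every nonempty closed $H$-stable subset of $\operatorname{Spec}A$ contains $\bar\rho$. See [WE18, Theorem 2.20, Proposition 3.6] and [PT21, Proposition 3.1].

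**(G2)** The ring $A$ is an $\mathcal O$-flat domain and a local complete intersection of dimension $7$. Its completion at $\bar\rho$ is the framed deformation ring with determinant $\psi$, which also has dimension $7$ [BIP23, Theorem 1.5 and §5].

**(G3)** The map $E^{\rm CH}[1/p]\to M_2(A[1/p])$ is injective ([Pro87]; see [PT21, Appendix A]). Hence $E\subset\mathrm{End}(V)$.

**(G4)** In the multiplicity-free case, $\mathfrak X=[\operatorname{Spec}S/T]$, where $\operatorname{Spec}S\subset\operatorname{Spec}A$ is the scheme of adapted representations. The graded $R$-algebra $S$ is generated by the two off-diagonal parts of $E^{\rm CH}$, and $S_0=R$ ([BC09, §1.3], [WE18, Theorem 2.27]). So $\mathrm{Hom}(V,-)$ is exact and takes coherent sheaves to finite $R$-modules, and $\mathrm{End}(V)=E$.

If $\bar\rho$ is irreducible, then $E=M_2(R)$, $\mathfrak X=\operatorname{Spec}R\times B\mu_2$ and $R_T=0$. By [PT21, Theorem 1.4], $\mathcal C$ is the category of discrete $E$-modules. Theorem 1.2 then holds with $\Lambda=E$ and $W=V$. **From now on $\bar\rho$ is reducible.**

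### 2.2. Equations near the reducible locus

The group $\Gamma$ has three topological generators $\gamma_1,\gamma_2,\gamma_3$ [NSW08, Theorem 7.4.1]. Choose a power series ring $R_\infty$ over $\mathcal O$ with a local surjection onto $R$, and put
$$P=R_\infty[a_i,b_i,c_i,d_i:\ 1\le i\le3].$$
Sending $\begin{pmatrix}a_i&b_i\\c_i&d_i\end{pmatrix}$ to the image of $\gamma_i$ gives an $H$-equivariant surjection $P\to A$. Call its kernel $\mathfrak i$. The $c_i$ have weight $2$ and the $b_i$ have weight $-2$. Put
$$P^+=P/(c_1,c_2,c_3),\qquad P^0=P^+/(b_1,b_2,b_3),\qquad A^+=A\otimes_PP^+,\qquad A^0=A\otimes_PP^0 .$$
Then $\mathfrak X_B=[\operatorname{Spec}A^+/B]$ is closed in the $\mathbb P^1$-bundle $\mathrm{pr}:\mathfrak P=[\operatorname{Spec}A/B]\to\mathfrak X$. On $\mathfrak P$ we have $\mathcal L=\mathcal O(-1)$. The rings $P^+$ and $A^+$ have weights $\le0$, and their weight zero parts are $P^0$ and $A^0$.

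The ring $A^0$ is generated over $R$ by eigenvalues, so it is finite over $R$. Its artinian points are the diagonal deformations with determinant $\psi$. The lower right entry therefore identifies $A^0$ with $R_T$. Each $R_\chi$ is the completed group ring of the pro-$p$ completion of $\mathbb Q_p^\times$. It is $\mathcal O$-flat, reduced, and Cohen–Macaulay of dimension $3$.

Let $J\subset E$ be the two-sided ideal generated by commutators. By (G1), $E/J$ is a quotient of $R_T$. The lower right entry gives an inverse, so
$$E/J=R_T. \tag{2.1}$$

**Lemma 2.1.** *Let $x$ be a closed point of $\operatorname{Spec}A^0$, with maximal ideal $\mathfrak n\subset P$. Then $\dim_k\mathfrak i/\mathfrak n\mathfrak i=\dim P_{\mathfrak n}-7$. The weights $2$ and $-2$ occur exactly once each in $\mathfrak i/\mathfrak n\mathfrak i$, and all other weights are $0$.*

*Proof.* Let $\mathfrak t$ be the tangent space of $P/\varpi$ at $x$, and let $\mathrm{ad}^0$ be the trace zero endomorphisms of the diagonal representation $x$. Obstruction theory gives an exact sequence
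$$0\to Z^1(\Gamma,\mathrm{ad}^0)\to\mathfrak t\to(\mathfrak i/\mathfrak n\mathfrak i)^*\to H^2(\Gamma,\mathrm{ad}^0).$$
The last map is the obstruction to lifting the universal representation, with determinant $\psi$, from $P/(\mathfrak i+\mathfrak n^n)$ to $P/(\mathfrak n\mathfrak i+\mathfrak n^n)$ for $n\gg0$. It preserves weights, because the obstruction can be computed from a set-theoretic lift with homogeneous entries.

The Euler characteristic formula gives $\dim Z^1-\dim H^2=6$, and each of the weights $\pm2$ contributes $2$. Thus $\dim\mathfrak i/\mathfrak n\mathfrak i\le\dim\mathfrak t-6=\dim P_{\mathfrak n}-7$. By (G2) the right side is the height of $\mathfrak i$. So equality holds and the last map is onto. The weights $\pm2$ occur three times each in $\mathfrak t$, which proves the claim. $\square$

Write $R_T[b]=R_T\otimes_{P^0}P^+$.

**Proposition 2.2.**

*(a) There is a linear form $\ell$ in $b_1,b_2,b_3$ giving a $B$-equivariant exact sequence*
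$$0\to R_T[b]\otimes\mathcal L^{-2}\xrightarrow{\ \ell\ }R_T[b]\to A^+\to0 .$$
*It vanishes at the closed point $\chi$ of $\operatorname{Spec}R_T$ if and only if $\chi^2=\bar\zeta$.*

*(b) As $B$-equivariant modules, $\mathrm{Tor}_1^P(A,P^+)\simeq A^+\otimes\mathcal L^2$, and $\mathrm{Tor}^P_j(A,P^+)=0$ for $j\ge2$.*

*(c) $\mathrm{Tor}^P_*(A,P^0)$ is an exterior algebra over $R_T$ on two generators of homological degree $1$ and weights $\pm2$.*

*(d) Some $r\in R$ kills $R_T$ and is nonzero in $A$.*

*Proof.* For (a)–(c) we treat one factor $R_\chi$ at a time. Let $x$ be its closed point, and invert the elements of weight $0$ in $P$ that do not vanish at $x$. By Lemma 2.1 and graded Nakayama, $\mathfrak i$ is then generated by a regular sequence $f_+,f_-,f_1,\dots,f_s$ of weights $2,-2,0,\dots,0$, with $s=\dim P_{\mathfrak n}-9$.

In $P^+$, the element $f_+$ vanishes, $f_-$ is linear in the $b_i$, and $f_1,\dots,f_s$ lie in $P^0_x$. These last elements cut out $R_\chi$. Since $\dim P^0_x-s=3=\dim R_\chi$, they form a regular sequence in $P^0_x$. This proves (c). It also shows that $A^+=R_T[b]/(\ell)$, where $\ell$ is the image of $f_-$.

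Let $\theta$ be a point of $R_\chi$ with values in $k$ or in a finite extension of $L$. The rational points of the fibre of $\operatorname{Spec}A^+$ over $\theta$ form the space $Z^1(\Gamma,\psi\theta^{-2})$. By Tate duality, its dimension is $3$ if $\psi\theta^{-2}$ is the cyclotomic character and $2$ otherwise. This proves the last claim of (a). It also shows that $\ell$ is nonzero on every component of the reduced scheme $\operatorname{Spec}R_\chi$, so $\ell$ is a nonzerodivisor.

The Koszul complex of $f_+,f_-,f_1,\dots,f_s$ on $P^+$ therefore has $H_0=A^+$, has $H_1$ free over $A^+$ on a generator of weight $2$, and has no other homology. That generator and $\ell$ have the top weight in $H_1$ and in the ideal $(\ell)$ respectively. So both are fixed by the unipotent radical of $B$, which gives the equivariance in (a) and (b).

By (a), $H\times^B\operatorname{Spec}A^+$ has dimension $6<7$. So the representation at the generic point of $\operatorname{Spec}A$ is absolutely irreducible. Its pseudorepresentation then lies outside the closed image of $\operatorname{Spec}R_T$ in $\operatorname{Spec}R$. This is (d). $\square$

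## 3. Representation theory of the reducible blocks

### 3.1. Notation and preliminaries

Let $\mathsf B=\mathsf T\mathsf N$ be the upper triangular Borel of $G$, and write $\operatorname{Ind}=\operatorname{Ind}_{\mathsf B}^G$. All representations of these groups have central character $\zeta$.

If $\chi^2\ne\bar\zeta$, then $\operatorname{Ind}\delta_\chi=\pi_\chi$ is irreducible. Otherwise it is a nonsplit extension of $\pi_\chi=\mathrm{Sp}\otimes\chi$ by $\chi\circ\det$. Let $\sigma_\chi$ be its socle. The irreducible objects of $\mathcal C$ are the constituents of the $\operatorname{Ind}\delta_\chi$ for $\chi\in\Xi$. Each occurs in the induction of exactly one irreducible representation of $\mathsf T$, with multiplicity one (see [PT21, §4.1]).

Let $I'$ and $I''$ be injective envelopes in $\mathcal C$ of $\bigoplus_\chi\pi_\chi$ and $\bigoplus_\chi\sigma_\chi$. Put
$$I=I'\oplus I'',\qquad\Lambda=\mathrm{End}_G(I),\qquad N(\pi)=\mathrm{Hom}_G(\pi,I)^\vee .$$
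Let $e\in\Lambda$ be the projector onto $I'$. We use the following results, again for all $p$.

**(R1)** The ring $R$ maps to the centre of $\mathcal C$, and $\Lambda$ is finite over $R$. Colmez's functor gives an $R$-algebra isomorphism $E\simeq\mathrm{End}_G(I')$, under which $E$ acts on $\mathrm{Hom}_G(\pi_\chi,I')$ by $\chi$ [PT21, Theorems 1.2–1.4 and §1.1]. The functor $N$ is the Morita equivalence of §1.2.

**(R2)** Injective objects of $\mathcal C$ are injective as smooth representations of $G$ and of $\mathrm{GL}_2(\mathbb Z_p)$ with the given central character [Paš13, Proposition 5.16, Corollaries 5.17–5.18].

**(R3)** Put $\vartheta=\varepsilon\otimes\varepsilon^{-1}$. For a representation $U$ of $\mathsf T$, let $U^\dagger$ be its Weyl conjugate twisted by $\vartheta$. Put
$$\mathcal J_0\pi=\pi_{\mathsf N},\qquad\mathcal J_1\pi=\mathrm{Ord}_{\mathsf B}(\pi)\otimes\vartheta .$$
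By [Eme10] (see [Paš13, §7.1]), these functors on locally finite representations satisfy:

- $\mathrm{Hom}_G(\pi,\operatorname{Ind}U)=\mathrm{Hom}_{\mathsf T}(\mathcal J_0\pi,U)$ and $\mathrm{Hom}_G(\operatorname{Ind}U,\pi)=\mathrm{Hom}_{\mathsf T}(U^\dagger,\mathcal J_1\pi)$;
- $\mathcal J_0\operatorname{Ind}U=U$ and $\mathcal J_1\operatorname{Ind}U=U^\dagger$, and $\mathcal J_1$ kills characters;
- a short exact sequence $0\to\pi_1\to\pi_2\to\pi_3\to0$ gives an exact sequence
$$0\to\mathcal J_1\pi_1\to\mathcal J_1\pi_2\to\mathcal J_1\pi_3\to\mathcal J_0\pi_1\to\mathcal J_0\pi_2\to\mathcal J_0\pi_3\to0 .$$

It follows that $\mathcal J_1\pi_\chi=\delta_\chi^\dagger$, that $\mathcal J_0\sigma_\chi=\delta_\chi$, and that $\mathcal J_0(\mathrm{Sp}\otimes\chi)=0$. An injective smooth representation of $\mathbb Z_p$ has no coinvariants, so (R2) shows that $\mathcal J_0$ kills injectives.

Let $I_{\mathsf T}$ be the injective envelope of $\bigoplus_\chi\delta_\chi$ among locally finite representations of $\mathsf T$, and put $\Pi=\operatorname{Ind}I_{\mathsf T}$. Since $\mathsf T$ modulo the centre is $\mathbb Q_p^\times$, the ring $\mathrm{End}(I_{\mathsf T})$ is abstractly isomorphic to $R_T$.

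The involution $\dagger$ permutes the $\delta_\chi$. The functor $\mathcal J_1$ preserves injectives, because its left adjoint is exact. Computing socles by adjunction gives
$$\mathcal J_1I'\simeq\mathcal J_1I''\simeq\mathcal J_1\Pi\simeq I_{\mathsf T}. \tag{3.1}$$

### 3.2. A resolution of the principal series

**Lemma 3.1.** *For $\pi\in\mathcal C$, the map $\mathrm{Ext}^1(\pi,\Pi)\to\mathrm{Hom}_{\mathsf T}(\mathcal J_1\pi,I_{\mathsf T})$ that sends an extension to its connecting homomorphism is injective.*

*Proof.* Let $X$ be an extension whose connecting map vanishes. Then $I_{\mathsf T}=\mathcal J_0\Pi\to\mathcal J_0X$ is injective, so it has a retraction. The adjoint map $X\to\Pi$ splits the extension. $\square$

**Lemma 3.2.** *If $\eta\in\mathcal C$ is a $k$-valued character, then $\mathrm{Ext}^2(\eta,\Pi)=0$.*

*Proof.* By (R2) and Shapiro's lemma, the group is $\mathrm{Ext}^2_{\mathsf B}(\eta,I_{\mathsf T})$ in smooth representations. For $i=0,1$, let $\mathsf B_i$ be generated by the centre and $\begin{pmatrix}\mathbb Z_p^\times&p^{-i}\mathbb Z_p\\0&1\end{pmatrix}$. Put $\mathsf T_0=\mathsf T\cap\mathsf B_0$.

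The representation $I_{\mathsf T}$ is injective over $\mathsf T_0$, and $\mathbb Z_p$ has cohomological dimension $1$. Hochschild–Serre therefore gives
$$\mathrm{Ext}^2_{\mathsf B_i}(\eta,I_{\mathsf T})=0,\qquad\mathrm{Ext}^1_{\mathsf B_i}(\eta,I_{\mathsf T})=\mathrm{Hom}_{\mathsf T_0}\big(\eta,\mathrm{Hom}(p^{-i}\mathbb Z_p,I_{\mathsf T})\big).$$
The group $\mathsf B$ acts transitively on the vertices and on the edges of the Bruhat–Tits tree, with stabilizer $\mathsf B_0$ in both cases. So $\mathrm{Ext}^2_{\mathsf B}(\eta,I_{\mathsf T})$ is the cokernel of $1-\phi$ on $\mathrm{Ext}^1_{\mathsf B_0}(\eta,I_{\mathsf T})$, where $\phi$ is conjugation to $\mathsf B_1$ followed by restriction to $\mathsf B_0$. A homomorphism on $p^{-1}\mathbb Z_p$ that is killed by $p$ vanishes on $\mathbb Z_p$. Hence $\phi=0$. $\square$

**Proposition 3.3.** *There is an exact sequence*
$$0\to\Pi\to I''\xrightarrow{\ \alpha\ }I'\to0 .$$
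*The induced maps $\mathcal J_1\Pi\to\mathcal J_1I''$ and $\mathcal J_1I'\to\mathcal J_0\Pi$ are isomorphisms.*

*Proof.* By adjunction the socle of $\Pi$ is $\bigoplus\sigma_\chi$. So $I''$ is an injective envelope of $\Pi$. Put $C=I''/\Pi$.

For irreducible $\pi$ we have $\mathrm{Hom}(\pi,C)=\mathrm{Ext}^1(\pi,\Pi)$. By Lemma 3.1 this space vanishes if $\pi$ is a character and has dimension at most one if $\pi=\pi_\chi$. So we may embed $C$ in $I'$.

An injective endomorphism of $I_{\mathsf T}$ is bijective. By (3.1), $\mathcal J_1\Pi\to\mathcal J_1I''$ is thus an isomorphism. Since $\mathcal J_0I''=0$, we obtain $\mathcal J_1C\simeq\mathcal J_0\Pi=I_{\mathsf T}$ and $\mathcal J_0C=0$. By (3.1) again, $\mathcal J_1C=\mathcal J_1I'$. Hence $\mathcal J_1(I'/C)=0$, and $I'/C$ contains no $\pi_\chi$.

For a character $\eta$ we have $\mathrm{Hom}(\eta,I'/C)\subset\mathrm{Ext}^1(\eta,C)=\mathrm{Ext}^2(\eta,\Pi)=0$. So $I'/C$ has zero socle, and $C=I'$. $\square$

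### 3.3. The commutator ideal

**Proposition 3.4.**

*(a) The functor $\mathcal J_1$ induces an isomorphism $R_T=E/J\simeq\mathrm{End}(\mathcal J_1I')$.*

*(b) For $I_0\in\{I',I''\}$ there is an exact sequence*
$$0\to\mathrm{Hom}(I_0,I'')\xrightarrow{\alpha\circ-}\mathrm{Hom}(I_0,I')\xrightarrow{\mathcal J_1}\mathrm{Hom}(\mathcal J_1I_0,\mathcal J_1I')\to0,$$
*whose last term is free of rank one over $R_T$. In particular, $\alpha$ identifies $\mathrm{Hom}(I',I'')$ with $J$.*

*(c) The map $y\mapsto y\alpha$ gives an exact sequence of $R$-modules $0\to E\to\mathrm{Hom}(I'',I')\to R_T\to0$.*

*Proof.* An endomorphism $u$ of $I_{\mathsf T}$ acts on $\Pi$ and extends to $I''$. The induced endomorphism of $I'$ acts on $\mathcal J_1I'\simeq\mathcal J_0\Pi$ by $u$. So $E\to\mathrm{End}(\mathcal J_1I')$ is onto. Its target is commutative, so it factors through $E/J$. A surjection between isomorphic noetherian rings is bijective, which proves (a).

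By injectivity of $I'$ and adjunction, $\mathrm{Hom}(I'',I')$ surjects onto
$$\mathrm{Hom}(\Pi,I')=\mathrm{Hom}(\mathcal J_1\Pi,\mathcal J_1I')=\mathrm{Hom}(\mathcal J_1I'',\mathcal J_1I'),$$
with kernel $E\alpha$. Together with (a) and (3.1), this gives (c) and the surjectivity and freeness in (b).

In (b), the first map is injective because $\mathrm{Hom}(I_0,\Pi)=\mathrm{Hom}(\mathcal J_0I_0,I_{\mathsf T})=0$. A map $g:I_0\to I'$ lifts along $\alpha$ if and only if its class in $\mathrm{Ext}^1(I_0,\Pi)$ vanishes. By Lemma 3.1 and Proposition 3.3, this happens if and only if $\mathcal J_1(g)=0$. $\square$

## 4. Eisenstein series and the window

### 4.1. Levels and constant terms

Let $\mathcal G$ be a bounded complex of $T$-equivariant $P$-modules with finitely generated cohomology. Put
$$\tau(\mathcal G)=\mathcal G\otimes^L_PP^0 .$$
This is a bounded complex with finitely many weights. If $\mathcal G$ is $H$-equivariant, the Weyl group exchanges $\tau(\mathcal G)_n$ and $\tau(\mathcal G)_{-n}$. In that case we say that $\mathcal G$ has *level at most $n$* if the weights of $\tau(\mathcal G)$ lie in $[-n,n]$.

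We will often use the following fact. If a bounded below complex $C$ of $B$-modules has weights $\le v$, then
$$\mathrm{RHom}_B(\mathcal L^v,C)=C_v. \tag{4.1}$$
Indeed, the functions on the unipotent radical that vanish at $1$ have negative weights, so the normalized cochains of positive degree do not contribute.

For $\mathcal G\in D^b(\mathfrak P)$ and $\mathcal F\in D^b(\mathfrak X)$, define complexes of $R_T$-modules
$$h_v(\mathcal G)=\mathrm{RHom}_{\mathfrak P}(A^+\otimes\mathcal L^v,\mathcal G),\qquad\mathrm{CT}_v(\mathcal F)=h_v(\mathrm{pr}^!\mathcal F),$$
where $\mathrm{pr}^!=\mathrm{pr}^*\otimes\mathcal L^2[1]$. Then $\mathrm{CT}_v(\mathcal F)=\mathrm{RHom}(\mathrm{Eis}_v(R_T),\mathcal F)$, and more generally
$$\mathrm{Hom}(\mathrm{Eis}_vM,\mathcal F)=\mathrm{Hom}_{D(R_T)}(M,\mathrm{CT}_v\mathcal F).$$

**Lemma 4.1.** *Let $\mathcal G\in D^b(\mathfrak P)$.*

*(a) If $\tau(\mathcal G)$ has weights $\le n$, then $h_v(\mathcal G)=0$ for $v>n-6$, and $h_{n-6}(\mathcal G)\simeq\tau(\mathcal G)_n[-3]$ over $R_\infty$.*

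*(b) If $\mathcal G$ comes from $D^b(\mathfrak X_B)$ and has weights $\le v$, then evaluation at $1\in A^+$ is an isomorphism $h_v(\mathcal G)\to\mathcal G_v$.*

*Proof.* Put $h'_v=\mathrm{RHom}_B(\mathcal L^v,\mathrm{RHom}_P(P^+,\mathcal G))$. Koszul duality for $c_1,c_2,c_3$ gives
$$\mathrm{RHom}_P(P^+,\mathcal G)=(\mathcal G\otimes_P^LP^+)\otimes\mathcal L^{-6}[-3].$$
The $b_i$ have negative weight. So $\mathcal G\otimes^L_PP^+$ and $\tau(\mathcal G)$ have the same top weight and the same part of that weight. By (4.1), the statements in (a) hold for $h'$.

We also have $h'_v=\mathrm{RHom}_{\mathfrak P}((A\otimes^L_PP^+)\otimes\mathcal L^v,\mathcal G)$. Proposition 2.2(b) therefore gives a triangle
$$h_v(\mathcal G)\to h'_v\to h_{v+2}(\mathcal G)[-1].$$
For $v>n-6$ this yields $h_v\simeq h_{v+2}[-2]\simeq h_{v+4}[-4]\simeq\cdots$. The $h_v$ are bounded below uniformly in $v$, so they vanish in this range. Then $h_{n-6}=h'_{n-6}$, proving (a).

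In (b), $\tau(\mathcal G)$ has weights $\le v+6$, so $h_v=h'_v$. The complex $\mathrm{RHom}_P(P^+,\mathcal G)$ is filtered by the $\mathcal G\otimes\bigwedge^j\langle c_1,c_2,c_3\rangle^*[-j]$, which have weights $\le v-2j$. Now apply (4.1). $\square$

**Corollary 4.2.** *An object $\mathcal F\in D^b(\mathfrak X)$ has level at most $n$ if and only if $\mathrm{CT}_v\mathcal F=0$ for all $v>n-4$. In that case*
$$\mathrm{CT}_{n-4}\mathcal F\simeq\tau(\mathcal F)_n[-2],$$
*and this complex lies in $D^b(\mathrm{mod}\,R_T)$. In particular, $\mathcal W$ consists of the objects of level at most $3$.*

*Proof.* Apply Lemma 4.1(a) to $\mathrm{pr}^!\mathcal F$. For the converse, take $n$ to be the top weight of $\tau(\mathcal F)$. The cohomology of $\tau(\mathcal F)$ is finite over $A^0=R_T$, hence over $R$. $\square$

### 4.2. The semiorthogonal decomposition

**Lemma 4.3.** *Let $M\in D^b(\mathrm{mod}\,R_T)$.*

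*(a) The complex $\mathrm{pr}_*((M\otimes_{P^0}P^+)\otimes\mathcal L^w)$ of $H$-equivariant $P$-modules has level at most $|w+2|+2$.*

*(b) $\mathrm{Eis}_wM$ lies in $D^b(\mathfrak X)$ and has level at most $|w+1|+3$.*

*(c) For $\mathcal G\in D^b(\mathfrak P)$ there is a triangle*
$$h_v(\mathcal G)\to\mathrm{CT}_v(\mathrm{pr}_*\mathcal G)\to\mathrm{CT}_{v+1}\big(\mathrm{pr}_*(\mathcal G\otimes\mathcal L^{-1})\big),$$
*whose first map is induced by the unit $\mathcal G\to\mathrm{pr}^!\mathrm{pr}_*\mathcal G$.*

*Proof.* The ring $P^0$ is regular, so $M$ is perfect over it. The Koszul resolution of $P^+$ then puts $(M\otimes_{P^0}P^+)\otimes\mathcal L^w$ in the thick subcategory generated by the $P\otimes\mathcal L^j$ with $w\le j\le w+6$. The complex $\mathrm{pr}_*(P\otimes\mathcal L^j)=P\otimes R\Gamma(\mathbb P^1,\mathcal O(-j))$ has level at most $|j-1|-1$. This gives (a).

By Proposition 2.2(a), $q^*M$ is the cone of a map $(M\otimes_{P^0}P^+)\otimes\mathcal L^{-2}\to M\otimes_{P^0}P^+$. So (b) follows from (a).

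The fibre of the unit in (c) is killed by $\mathrm{pr}_*$. By the projective bundle formula it is $\mathcal L\otimes\mathrm{pr}^*\mathcal F'$ for some $\mathcal F'$. Applying $\mathrm{pr}_*(-\otimes\mathcal L^{-1})$ gives $\mathcal F'=\mathrm{pr}_*(\mathcal G\otimes\mathcal L^{-1})$. Finally, $h_v(\mathcal L\otimes\mathrm{pr}^*\mathcal F')=\mathrm{CT}_{v+1}(\mathcal F')[-1]$. $\square$

**Theorem 4.4.** *The functor $\mathrm{Eis}_w$ is fully faithful for $w\ge0$, and*
$$D^b(\mathfrak X)=\langle\mathcal W,\operatorname{im}\mathrm{Eis}_0,\operatorname{im}\mathrm{Eis}_1,\operatorname{im}\mathrm{Eis}_2,\dots\rangle .$$
*The image of $\mathrm{Eis}_w$ has the parity of $w$.*

*Proof.* Let $w\ge0$ and $\mathcal G=q^*M\otimes\mathcal L^w$. By Lemma 4.1(b), the natural map $M\to h_w(\mathcal G)$ is an isomorphism. The object $\mathrm{Eis}_{w-1}M$ has level at most $w+3$, so $\mathrm{CT}_{w+1}\mathrm{Eis}_{w-1}M=0$. By Lemma 4.3(c), the unit $M\to\mathrm{CT}_w\mathrm{Eis}_wM$ is an isomorphism. This is full faithfulness.

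The object $\mathrm{Eis}_wM$ has level at most $w+4$, so $\mathrm{CT}_v\mathrm{Eis}_wM=0$ for $v>w$. Together with the definition of $\mathcal W$, this gives semiorthogonality.

Suppose that $\mathcal F$ has level at most $w+4$, with $w\ge0$. Then $\mathrm{CT}_w\mathcal F\in D^b(\mathrm{mod}\,R_T)$ by Corollary 4.2. The cone of the counit $\mathrm{Eis}_w\mathrm{CT}_w\mathcal F\to\mathcal F$ is killed by $\mathrm{CT}_v$ for all $v\ge w$, so it has level at most $w+3$. After finitely many such steps we reach $\mathcal W$. $\square$

### 4.3. Cohomology on the window

In the scalar case the closed point $x=\bar\rho$ has stabilizer $H_k$, so global sections on $\mathfrak X$ are not exact. We handle this case with tilting modules.

Let $\mathrm{Til}(j)$ be the indecomposable tilting $H$-module over $\mathcal O$ of highest weight $j$, so that $\mathrm{Til}(1)=\mathrm{Std}$. Its reduction is indecomposable and has a one-dimensional highest weight space. The ring $\mathcal O[M_2^3]$ has a good filtration. Hence the equivariant modules $P\otimes\mathrm{Til}(j)$ have no higher Ext groups among themselves. See [Jan03, Chapters B and E] and [Don92].

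We also use Donkin's theorem ([Don92]; see [DP17]). It says that $P^H$ is generated over $R_\infty$ by the traces and determinants of words in the three generic matrices, and that $M_2(P)^H$ is generated over $P^H$ by these matrices. Their images in $M_2(A)$ therefore lie in the images of $R$ and $E$ respectively.

In the scalar case, let $\Sigma\subset P^H$ be the set of invariants that do not vanish at $x$. They map to units of $A$. Call a bounded complex $K$ of finite sums of the modules $P_\Sigma\otimes\mathrm{Til}(j)$ *minimal* if no component of its differential is invertible at $x$. Write $K(x)$ for its fibre at $x$.

**Lemma 4.5.** *Assume that $\bar\rho$ is scalar. Let $\mathcal G$ be a bounded complex of $H$-equivariant $P$-modules with finitely generated cohomology. Then $\mathcal G_\Sigma$ is represented by a minimal complex $K$, which may be taken odd if $\mathcal G$ is odd.*

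*If $\mathcal G$ has level at most $n$, then only the $\mathrm{Til}(j)$ with $j\le n$ occur in $K$. If in addition $\tau(\mathcal G)_n\in D^{\le m}$, then $\mathrm{Til}(n)$ occurs only in degrees $\le m$.*

*Proof.* We first show that a finitely generated equivariant $P$-module $Y$ lies in the triangulated category generated by the $P\otimes\mathrm{Til}(j)$.

Let $X\subset P$ be the $\mathcal O$-span of the twelve variables. Choose an $H$-stable finite $R_\infty$-submodule $Y^{(0)}$ that generates $Y$, and put $Y^{(i)}=P_{\le i}Y^{(0)}$, using the filtration of $P$ by degree. The Koszul resolution $P\otimes\bigwedge^\bullet X\otimes_{R_\infty}Y$ of $Y$ is the union over $t$ of the subcomplexes $P\otimes\bigwedge^\bullet X\otimes_{R_\infty}Y^{(t-\bullet)}$. Their successive quotients are induced from the graded pieces of the Koszul complex of $\mathrm{gr}\,Y$, so they are acyclic for $t\gg0$. One of these subcomplexes therefore resolves $Y$.

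It now suffices to treat $P\otimes_{R_\infty}Y'$, where $Y'$ is an $H$-module that is finite over $R_\infty$. Let $j$ be its highest weight. Frobenius reciprocity gives maps
$$Y'\to\mathrm{Sym}^j\mathrm{Std}\otimes Y'_{-j}\leftarrow\mathrm{Til}(j)\otimes Y'_{-j},$$
whose kernels and cokernels have smaller highest weight. The $R_\infty$-module $Y'_{-j}$ has a finite free resolution. The claim follows by induction on $j$.

By the vanishing of Ext groups, $\mathcal G$ is now represented by a bounded complex of sums of the $P\otimes\mathrm{Til}(j)$. If $\mathcal G$ is odd, discard the even part of this complex. After localization, a component that is invertible at $x$ has unit determinant and can be cancelled. This produces $K$.

Let $j$ be the largest weight occurring in $K$. An endomorphism of $\mathrm{Til}(j)_k$ that is nonzero in weight $j$ is not nilpotent, so it is invertible. Hence $K(x)_j$ has zero differential. It also represents the derived fibre of $\tau(\mathcal G)_j$ at $x$. This proves the remaining claims. $\square$

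**Proposition 4.6.** *We have $\mathrm{RHom}(V,V)=E$.*

*Proof.* By (G4) we may assume that $\bar\rho$ is scalar. Let $K$ be a minimal complex for $\mathrm{Std}\otimes\mathfrak i$. Since $\mathfrak i$ is generated at $x$ by a regular sequence,
$$H^{-j}(K(x))=\mathrm{Std}\otimes\textstyle\bigwedge^{j+1}(\mathfrak i/\mathfrak n\mathfrak i)\qquad(j\ge0),$$
and $K(x)$ has no cohomology in positive degrees.

By Lemma 2.1, these exterior powers have only the weights $0,\pm2$. Their composition factors are therefore $k$ and the simple module $L(2)$. If $p>2$, then $L(2)=\mathrm{Sym}^2\mathrm{Std}_k$. If $p=2$, then $\mathrm{Std}\otimes L(2)=\mathrm{Sym}^3\mathrm{Std}_k$. In both cases $\mathrm{Std}\otimes L(2)$ has a good filtration, and hence so does every $H^{-j}(K(x))$.

It follows that $\mathrm{Hom}_{D(H_k)}(Y,K(x)[d])=0$ for every tilting module $Y$ and every $d>0$. Suppose that the top degree $d$ of $K$ is positive. Taking $Y=K(x)^d$ shows that $K(x)^{d-1}\to K(x)^d$ is split surjective. By Krull–Schmidt this contradicts minimality.

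So $K$ lies in degrees $\le0$, and $H^j(H,M_2(\mathfrak i_\Sigma))=0$ for $j>0$. The same vanishing holds for $M_2(P_\Sigma)$. Hence $\mathrm{Ext}^{j}(V,V)=0$ for $j>0$, and $M_2(P_\Sigma)^H\to\mathrm{End}(V)$ is onto. Donkin's theorem and (G3) now give $\mathrm{End}(V)=E$. $\square$

Put $Z=\mathrm{Eis}_{-1}(R_T)$. For $\mathcal F\in\mathcal W$, Corollary 4.2 gives
$$\mathrm{RHom}(Z,\mathcal F)\simeq\tau(\mathcal F)_3[-2]. \tag{4.2}$$

**Proposition 4.7.** *Let $\mathcal F\in\mathcal W^{\rm odd}$.*

*(a) The complexes $\mathrm{RHom}(V,\mathcal F)$ and $\mathrm{RHom}(Z,\mathcal F)$ lie in $D^b(\mathrm{mod}\,R)$.*

*(b) If $\mathcal F\in D^{\le0}$, then $\mathrm{RHom}(V,\mathcal F)\in D^{\le1}$ and $\mathrm{RHom}(Z,\mathcal F)\in D^{\le2}$.*

*(c) If $\mathrm{RHom}(V,\mathcal F)\in D^{\le0}$ and $\mathrm{RHom}(Z,\mathcal F)\in D^{\le1}$, then $\mathcal F\in D^{\le0}$.*

*Proof.* The claims about $Z$ in (a) and (b) follow from (4.2). The second hypothesis in (c) says that $\tau(\mathcal F)_{\pm3}\in D^{\le-1}$.

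In the multiplicity-free case, (a) and (b) follow from (G4). For (c), suppose that the top cohomological degree $d$ of $\mathcal F$ is positive. The fibre of $H^d\mathcal F$ at $x$ is nonzero by (G1). It is a quotient of $H^d\tau(\mathcal F)$, so it has only the weights $\pm1$. Thus the graded $S$-module $H^d\mathcal F$ is nonzero in degree $1$ or $-1$. This gives $H^d\mathrm{RHom}(V,\mathcal F)=\mathrm{Hom}(V,H^d\mathcal F)\neq0$, a contradiction.

In the scalar case, represent $\mathcal F$ by a minimal complex $K$ involving only $\mathrm{Til}(1)$ and $\mathrm{Til}(3)$. Let $d$ be its top degree. We have $\mathrm{RHom}(V,\mathcal F)=(\mathrm{Std}^*\otimes K)^H$. This is a bounded complex of finite modules over the noetherian ring $P^H_\Sigma$, which acts on its cohomology through the image of $R$ in $A$. This proves (a).

By minimality, a differential between two terms involving only $\mathrm{Til}(1)$ vanishes at $x$. In (b), $\mathrm{Til}(3)$ occurs only in degrees $\le0$. If $d\ge2$, the last differential would be surjective and would vanish at $x$. So $d\le1$.

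In (c), $\mathrm{Til}(3)$ occurs only in degrees $\le-1$. If $d\ge1$, the vanishing of $H^d\mathrm{RHom}(V,\mathcal F)$ gives a section of $K^{d-1}\to K^d$. But this map vanishes at $x$. So $d\le0$. $\square$

## 5. The tensor kernel and its endomorphism algebra

### 5.1. The candidate sheaf

Restriction from $\mathfrak P$ to $\mathfrak X_B$ gives a map $V=\mathrm{pr}_*\mathcal L^{-1}\to Z$.

**Lemma 5.1.** *The complex $Z$ is a sheaf, and there is an exact sequence $V^{\oplus3}\to V\to Z\to0$.*

*Proof.* For $w\le1$, the functor $R^1\mathrm{pr}_*$ kills every quotient of $\mathcal L^w$. So $Z$ and $\mathrm{Eis}_1(R_T)$ are sheaves.

Let $\mathcal K$ be the Koszul complex of $c_1,c_2,c_3$ on $\mathfrak P$, twisted by $\mathcal L^{-1}$. Proposition 2.2(b) gives a triangle $\mathrm{Eis}_1(R_T)[1]\to\mathrm{pr}_*\mathcal K\to Z$. Hence $H^0(\mathrm{pr}_*\mathcal K)=Z$.

The terms of $\mathcal K$ in degrees $0,-1,-2,-3$ are $\mathcal L^{-1}$, $\mathcal L^{\oplus3}$, $(\mathcal L^3)^{\oplus3}$ and $\mathcal L^5$. They contribute to $\mathrm{pr}_*\mathcal K$, in this order, $V$ in degree $0$, nothing, $V^{\oplus3}$ in degree $-1$, and a bundle in degree $-2$. So $H^0(\mathrm{pr}_*\mathcal K)$ is the cokernel of a map $V^{\oplus3}\to V$. $\square$

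**Definition.** Put $Q=\ker(V\to Z)$ and $W=V\oplus Q$.

### 5.2. Vanishing of higher Exts

**Proposition 5.2.** *The sheaf $W$ lies in $\mathcal W^{\rm odd}$, and $\mathrm{Ext}^j(W,W)=0$ for $j>0$. We have $\mathrm{Hom}(V,Q)=J$, and $\mathrm{Hom}(V,-)$ induces an isomorphism*
$$\mathrm{End}(W)\simeq\mathrm{End}_E(E\oplus J)$$
*onto the endomorphisms of the right $E$-module $E\oplus J$. There is an exact sequence of $R$-modules*
$$0\to E\to\mathrm{Hom}_E(J,E)\to R_T\to0. \tag{5.1}$$

*Proof.* By Proposition 2.2(c), $V$ has level at most $3$ and $\tau(V)_3\simeq R_T[1]$. By Lemma 4.3(b), $Z$ has level at most $3$. So $V,Q\in\mathcal W^{\rm odd}$.

By (4.1),
$$\mathrm{RHom}(V,Z)=R\Gamma(B,\mathrm{Std}^*\otimes A^+\otimes\mathcal L^{-1})=R_T .$$
The induced map $E\to R_T$ is the lower right entry. By (2.1) and Proposition 4.6, $\mathrm{RHom}(V,Q)=J$.

Let $\mathcal F$ be $V$ or $Q$. It is a quotient of $V^{\oplus3}$, so $H^0\tau(\mathcal F)$ has only the weights $\pm1$. By (4.2), $\mathrm{Ext}^j(Z,\mathcal F)=0$ for $j\ge2$. The exact sequence
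$$\mathrm{Ext}^j(V,\mathcal F)\to\mathrm{Ext}^j(Q,\mathcal F)\to\mathrm{Ext}^{j+1}(Z,\mathcal F)$$
then gives $\mathrm{Ext}^j(Q,\mathcal F)=0$ for $j\ge1$. Also $\mathrm{RHom}(Z,V)\simeq R_T[-1]$ by (4.2). This gives an exact sequence $0\to E\to\mathrm{Hom}(Q,V)\to R_T\to0$.

The evaluation map $J\otimes_EV\to Q$ is onto by Lemma 5.1. It becomes bijective after inverting the element $r$ of Proposition 2.2(d), which kills both $E/J$ and $Z$. Since $A$ is a domain, $r$ is injective on $\mathcal F$. Therefore
$$\mathrm{Hom}(Q,\mathcal F)=\mathrm{Hom}(J\otimes_EV,\mathcal F)=\mathrm{Hom}_E(J,\mathrm{Hom}(V,\mathcal F)).$$
The remaining claims follow. $\square$

### 5.3. Endomorphism algebra isomorphism

By Proposition 3.4, $\Lambda e=\mathrm{Hom}_G(I',I)=E\oplus J$. Left multiplication gives a homomorphism of $R$-algebras
$$\theta:\Lambda\to\mathrm{End}_E(E\oplus J)=\mathrm{End}(W).$$
It sends $\alpha$ to the inclusion $Q\subset V$.

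**Theorem 5.3.** *The map $\theta$ is an isomorphism.*

*Proof.* Let $\mathfrak a\subset R$ be the preimage of $\Lambda e\Lambda$. We first show that $\mathfrak a$ kills the kernel and cokernel of $\theta$. If $\theta(\lambda)=0$, then $\lambda\Lambda e\Lambda=0$. If $\phi\in\mathrm{End}_E(\Lambda e)$, $\mu\in\Lambda e$ and $\nu\in e\Lambda$, then $\phi\circ\theta(\mu\nu)=\theta(\phi(\mu)\nu)$. This proves the claim.

Finite length $\Lambda/\Lambda e\Lambda$-modules correspond to representations all of whose constituents are characters. The perfect group $\mathrm{SL}_2(\mathbb Q_p)$ acts trivially on such a representation. This group and the centre generate a subgroup of finite index in $G$. So $\Lambda/\Lambda e\Lambda$ is finite over $\mathcal O$, and $\dim R/\mathfrak a\le1$. On the other hand, $R_T$ has depth $3$ over $R$. Thus $R_T$ has no nonzero element killed by $\mathfrak a$.

We now check $\theta$ on each matrix entry. It is bijective on $\mathrm{Hom}(I',I)$ by construction.

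On $\mathrm{Hom}(I'',I')$, it gives a map from the sequence of Proposition 3.4(c) to (5.1) which is the identity on $E$. The induced $R$-linear map $R_T\to R_T$ has kernel and cokernel killed by $\mathfrak a$. It is therefore injective. If its cokernel were nonzero, it would have depth at least $2$ and dimension at most $1$, which is impossible. So $\theta:\mathrm{Hom}(I'',I')\to\mathrm{Hom}_E(J,E)$ is bijective.

Finally, consider $\mathrm{End}(I'')\to\mathrm{End}_E(J)$. Composition with $\alpha$ embeds this map in the bijection just obtained. So it is injective, and its cokernel embeds in
$$\mathrm{Hom}(I'',I')/\alpha\,\mathrm{End}(I'')\simeq R_T,$$
by Proposition 3.4(b). The cokernel is killed by $\mathfrak a$, so it vanishes. $\square$

**Remark 5.4.** The proof of Proposition 5.2 shows that $W$ is the maximal $R$-torsion-free quotient of $\Lambda e\otimes_EV$. This is the recipe of [DEG26, §3.6] and [Dow26, §4.1]. The only difference is that an irreducible principal series occurs twice in the socle of $I$, which changes $\Lambda$ by a Morita equivalence.

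## 6. Equivalences of derived categories

### 6.1. Generation of the window

Let $F=-\otimes^L_\Lambda W$, with right adjoint $\Phi=\mathrm{RHom}(W,-)$. At first $F$ takes $D^b(\mathrm{mod}\,\Lambda)$ only to bounded above complexes, since $\Lambda$ can have infinite global dimension.

**Lemma 6.1.**

*(a) If $\mathcal F\in\mathcal W^{\rm odd}$, then $\Phi\mathcal F\in D^b(\mathrm{mod}\,\Lambda)$ and the counit $F\Phi\mathcal F\to\mathcal F$ is an isomorphism.*

*(b) If $N\in D^b(\mathrm{mod}\,\Lambda)$ and $FN$ is bounded, then $FN\in\mathcal W^{\rm odd}$ and the unit $N\to\Phi FN$ is an isomorphism.*

*Proof.* Combine Proposition 4.7 with the sequence $0\to Q\to V\to Z\to0$. For $\mathcal F\in\mathcal W^{\rm odd}$ this gives $\Phi\mathcal F\in D^b(\mathrm{mod}\,\Lambda)$ and
$$\Phi\mathcal F\in D^{\le0}\ \Rightarrow\ \mathcal F\in D^{\le0}\ \Rightarrow\ \Phi\mathcal F\in D^{\le1}. \tag{6.1}$$

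Resolve $N\in D^b(\mathrm{mod}\,\Lambda)$ by finitely generated projectives, and let $N_n$ be the subcomplex in degrees $\ge-n$. The cones of $N_n\to N$ and $FN_n\to FN$ lie in $D^{<-n}$. By Proposition 5.2 and Theorem 5.3, $FN_n\in\mathcal W^{\rm odd}$ and $\Phi FN_n=N_n$.

For (a), take $N=\Phi\mathcal F$. The cone of $FN_n\to\mathcal F$ lies in $\mathcal W^{\rm odd}$, and $\Phi$ sends it into $D^{<-n}$. By (6.1), the cone itself lies in $D^{<-n}$. So does the cone of $FN\to\mathcal F$. Since $n$ is arbitrary, the counit is an isomorphism.

For (b), each cohomology group of $\tau(FN)$ agrees with that of $\tau(FN_n)$ for large $n$. So $FN\in\mathcal W^{\rm odd}$. By (6.1), the cone of $N_n=\Phi FN_n\to\Phi FN$ lies in $D^{\le-n}$. Let $n\to\infty$. $\square$

### 6.2. Images of irreducible representations

We write $F(\pi)$ for $F(N(\pi))$.

*Proof of Theorem 1.3.* Put $N_Z=\mathrm{Hom}(W,Z)$. The sequence
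$$0\to\mathrm{Hom}(W,Q)\to\mathrm{Hom}(W,V)\to N_Z\to0$$
is a projective resolution, so $F(N_Z)=Z$. By Theorem 5.3 and Proposition 3.4(b), $N_Z=\mathrm{Hom}_{\mathsf T}(\mathcal J_1I,\mathcal J_1I')$. The left action of $E$ on $N_Z$ makes it a free $R_T$-module of rank two. The corresponding action on $Z$ is the Galois action on $V/\mathcal L$, which is the action of $R_T$ through $q$.

For $U\in\mathcal C^{\rm fl}_{\mathsf T}$ put
$$M(U)=\mathrm{Hom}_G(\operatorname{Ind}U,I')^\vee=\mathrm{Hom}_{\mathsf T}(U^\dagger,\mathcal J_1I')^\vee .$$
This is an equivalence onto finite length $R_T$-modules, by (3.1) and Proposition 3.4(a). Composition of maps gives a $\Lambda$-linear map
$$M(U)\otimes_{R_T}N_Z\to\mathrm{Hom}_{\mathsf T}(U^\dagger,\mathcal J_1I)^\vee=N(\operatorname{Ind}U).$$
It is bijective because $\mathcal J_1I\simeq(\mathcal J_1I')^{\oplus2}$. Resolving $M(U)$ by free $R_T$-modules, we obtain
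$$F(\operatorname{Ind}U)=M(U)\otimes^L_{R_T}Z=\mathrm{Eis}_{-1}(M(U)).$$

By (R1), $M(\delta_\chi)$ is the residue field of $R_\chi$. Put $\mathcal G_w=\mathrm{pr}_*(\mathcal L^w|_{\mathfrak X_\chi})$. This is a sheaf for $w\le1$, as in Lemma 5.1. If $\chi^2\ne\bar\zeta$, then $\ell$ is nonzero at $\chi$, and $F(\pi_\chi)=\mathcal G_{-1}$.

Suppose that $\chi^2=\bar\zeta$. Then $\ell$ vanishes at $\chi$, the structure sheaf of $\mathfrak X_\chi$ is $k\otimes_{P^0}P^+$, and there is a triangle
$$\mathcal G_{-3}[1]\to F(\operatorname{Ind}\delta_\chi)\to\mathcal G_{-1}. \tag{6.2}$$
By Lemma 4.3(a), $\mathcal G_{-1}$ and $\mathcal G_{-3}$ lie in $\mathcal W^{\rm odd}$, and $\mathcal G_{-2}$ has level at most $2$. By (4.1), $\mathrm{RHom}(V,\mathcal G_{-3})=0$ and $\mathrm{RHom}(V,\mathcal G_{-1})=k$, on which $E$ acts by $\chi$.

Since $\mathrm{CT}_0\,\mathcal G_{-2}=0$, Lemmas 4.3(c) and 4.1(b) give $\mathrm{RHom}(Z,\mathcal G_{-1})=k$, spanned by the restriction map. This map is nonzero and $V\to Z$ is onto. So $\mathrm{RHom}(Z,\mathcal G_{-1})\to\mathrm{RHom}(V,\mathcal G_{-1})$ is an isomorphism, and $\mathrm{RHom}(Q,\mathcal G_{-1})=0$. Thus $\Phi\mathcal G_{-1}=N(\pi_\chi)$.

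Apply $\Phi$ to (6.2) and use Lemma 6.1(b). We get a map $N(\operatorname{Ind}\delta_\chi)\to N(\pi_\chi)$ that is bijective on $e$-parts, hence surjective. Its kernel is $N(\chi\circ\det)$. So $\Phi(\mathcal G_{-3}[1])=N(\chi\circ\det)$. Lemma 6.1(a) now gives both formulas. $\square$

### 6.3. Proof of the main theorem

*Proof of Theorem 1.2.* Proposition 5.2 and Theorem 5.3 give $\mathrm{REnd}(W)=\Lambda$.

We show that $H^{-j}(FN)=0$ for all $j\ge2$ and all $N\in\mathrm{mod}\,\Lambda$, by induction on the dimension of $N$ over $R$. Modules of finite length are covered by Theorem 1.3. In general, we may divide by the $\mathfrak m$-power torsion and choose an $N$-regular element $t\in\mathfrak m$. By induction $H^{-j}F(N/tN)=0$, so $t$ is surjective on the coherent sheaf $H^{-j}(FN)$. This sheaf then vanishes at $\bar\rho$, and hence everywhere by (G1).

So $F$ has amplitude $[-1,0]$. By Lemma 6.1 it is an equivalence onto $\mathcal W^{\rm odd}$, proving (a). Part (b) follows from (a) and the odd part of Theorem 4.4.

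For (c), note that an object of any of these bounded categories has $\mathfrak m$-power torsion cohomology if and only if a power of $\mathfrak m$ kills its identity morphism. The embeddings and projections in (b) are $R$-linear, so they preserve this property. By the Artin–Rees lemma, the torsion objects of $D^b(\mathrm{mod}\,\Lambda)$ and $D^b(\mathrm{mod}\,R_T)$ form the bounded derived categories of finite length modules. These are $D^b(\mathcal C^{\rm fl})$ and $D^b(\mathcal C_{\mathsf T}^{\rm fl})$. $\square$

**Corollary 6.2.** *The image of $F$ is stable under $\mathbb D=R\mathcal Hom(-,\mathcal O_{\mathfrak X})$. The functor $F:D^b(\mathrm{mod}\,\Lambda)\to D^b(\mathfrak X)^{\rm odd}$ has both a left and a right adjoint.*

*Proof.* This is clear for irreducible $\bar\rho$. In general $A$ is Gorenstein, so $\mathbb D$ is a duality on $D^b(\mathfrak X)$. Up to a shift,
$$\mathrm{RHom}_P(\mathcal F,P)=\mathbb D\mathcal F\otimes\det(\mathfrak i/\mathfrak i^2)^{-1}.$$
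By Lemma 2.1, this determinant has weight $0$ along $\operatorname{Spec}A^0$. So the weights of $\tau(\mathbb D\mathcal F)$ are the negatives of those of $\tau(\mathcal F)$, and $\mathbb D$ preserves $\mathcal W^{\rm odd}$. Theorem 1.2(b) gives a left adjoint to the inclusion of $\mathcal W^{\rm odd}$. Conjugating it by $\mathbb D$ gives a right adjoint. $\square$

**Corollary 6.3.** *For every prime $p$ there are fully faithful functors*
$$\mathcal D(\mathcal C)\hookrightarrow\operatorname{Ind}D^b(\mathcal C^{\rm fl})\hookrightarrow\mathrm{IndCoh}(\mathfrak X).$$

*Proof.* The functor $F$ is a derived tensor product, so it lifts to the derived $\infty$-categories. Its ind-completion on torsion objects is the second functor.

Since $\Lambda$ is finite over $R$, the category $\mathcal D(\mathcal C)$ is the full subcategory of $\mathcal D(\Lambda)$ with $\mathfrak m$-power torsion cohomology. The argument of [Dow26, §§5.4–5.5] proves this for any such algebra. This subcategory is compactly generated by the Koszul complex over $\Lambda$ on generators of $\mathfrak m$. Its compact objects therefore form a full subcategory of $D^b(\mathcal C^{\rm fl})$. Ind-completing this inclusion gives the first functor. $\square$

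## References

- [BC09] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).
- [BIP23] G. Böckle, A. Iyengar, V. Paškūnas, *On local Galois deformation rings*, Forum Math. Pi 11 (2023).
- [BK26] A. Bertoloni Meli, T. Koshikawa, *Cuspidal sheaves on the stack of L-parameters*, arXiv:2611.00220.
- [BPT26] C. Bu, T. Pădurariu, Y. Toda, *Semiorthogonal decompositions for stacks*, arXiv:2605.25976.
- [DEG26] A. Dotto, M. Emerton, T. Gee, *A categorical $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$*, arXiv:2603.26887.
- [Don92] S. Donkin, *Invariants of several matrices*, Invent. Math. 110 (1992).
- [Dow26] C. J. Dowd, *The 3-adic Steinberg block and a categorical 3-adic local Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_3)$*, arXiv:2610.25055.
- [DP17] C. De Concini, C. Procesi, *The invariant theory of matrices*, Univ. Lecture Ser. 69, AMS, 2017.
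- [EGH25] M. Emerton, T. Gee, E. Hellmann, *An introduction to the categorical $p$-adic Langlands program*, Proc. Sympos. Pure Math. 112.2 (2025).
- [Eme10] M. Emerton, *Ordinary parts of admissible representations of $p$-adic reductive groups I, II*, Astérisque 331 (2010).
- [Jan03] J. C. Jantzen, *Representations of algebraic groups*, 2nd ed., AMS, 2003.
- [JNW26] C. Johansson, J. Newton, C. Wang-Erickson, *Moduli stacks of Galois representations and the $p$-adic local Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$*, Compos. Math. 162 (2026).
- [NSW08] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of number fields*, 2nd ed., Springer, 2008.
- [Paš13] V. Paškūnas, *The image of Colmez's Montreal functor*, Publ. Math. IHÉS 118 (2013).
- [PaT23] T. Pădurariu, Y. Toda, *Quasi-BPS categories for symmetric quivers with potential*, arXiv:2309.08425.
- [Pro87] C. Procesi, *A formal inverse to the Cayley–Hamilton theorem*, J. Algebra 107 (1987).
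- [PT21] V. Paškūnas, S.-N. Tung, *Finiteness properties of the category of mod $p$ representations of $\mathrm{GL}_2(\mathbb Q_p)$*, Forum Math. Sigma 9 (2021).
- [ŠV21] Š. Špenko, M. Van den Bergh, *Semi-orthogonal decompositions of GIT quotient stacks*, Selecta Math. 27 (2021).
- [WE18] C. Wang-Erickson, *Algebraic families of Galois representations and potentially semi-stable pseudodeformation rings*, Math. Ann. 371 (2018).
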